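\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bM}{\partial_\infty M}
\title{\bf Nonlinear Martin representation of the solutions of viscous Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\small{\bf Abstract} We classify all the solutions of (E) $-\Delta u+|\nabla u|^q=0$, $q>1$, on a simply connected complete manifold of pinched negative curvature, with no condition of sign or growth. Up to additive constants they correspond one-to-one to the probability measures on the sphere at infinity. The measure is the harmonic measure of the linearized operator. By the same principle we classify the entire solutions of $-\Delta u+|\nabla u|^q=\lambda$ in $\R^N$, and the entire solutions with bounded gradient of $u_t-\Delta u+H(\nabla u)=0$ for every $C^2$ Hamiltonian with positive definite Hessian. This extends the representation theorems of Anderson-Schoen, Caffarelli-Littman and Widder to equations for which no Hopf-Cole transformation is available.}\smallskip

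\noindent{\it\footnotesize 2020 Mathematics Subject Classification}. {\scriptsize 35J62, 35F21, 35B08, 31C35, 58J32, 60J60}.\\
{\it\footnotesize Key words}. {\scriptsize Hamilton-Jacobi equations; entire solutions; Martin boundary; harmonic measure; negative curvature; viscous conservation laws.}

\tableofcontents

\section{Introduction}

Let $M$ be a complete noncompact Riemannian manifold of dimension $N\geq2$ and let $q>1$. This article is concerned with the set of all solutions of
\begin{equation}\label{E}
-\Delta u+|\nabla u|^q=0\qquad\text{in }M .
\end{equation}
Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron \cite{BGV} obtained universal gradient estimates for this equation and its $p$-Laplace analogue, extending a Euclidean estimate of Lions \cite{Li}. For the Laplacian their Theorem F states that, if $Ric\geq(1-N)B^2$, every solution satisfies
\begin{equation}\label{grad}
|\nabla u|\leq c_{N,q}B^{\frac1{q-1}}\qquad\text{in }M .
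\end{equation}
For $B=0$ this is a Liouville theorem. When the Liouville property fails, (\ref{grad}) shows that the solutions form a compact set modulo constants, but it does not say what they are. We answer this question in the three basic situations where the property fails:\medskip

\noindent 1- The curvature is negative.\smallskip

\noindent 2- The space is flat and a positive constant is added to the right-hand side.\smallskip

\noindent 3- The space is flat and the solution depends on time.\medskip

When $q=2$ these are linear problems, since $e^{-u}$ is then a positive solution of a linear equation, and Martin's theory represents $e^{-u}$ by a measure. When $q\neq2$ there is no such change of unknown. We show that the measure survives nevertheless: it describes the behaviour at infinity of the diffusion generated by the {\it linearized} operator
\begin{equation}\label{L}
L_u=\Delta-q|\nabla u|^{q-2}\langle\nabla u,\nabla\,\cdot\,\rangle .
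\end{equation}
In the first statement $o\in M$ is a fixed point and $\bM$ is the sphere at infinity.

\begin{thmA}
Let $q>1$ and let $M$ be complete and simply connected, with $-B^2\leq Sec\leq-1$. For any solution $u\in C^2(M)$ of (\ref{E}), the diffusion generated by $L_u$ and issued from $o$ converges almost surely to a point of $\bM$. Let $\omega_u$ be the law of this point. Then $u\mapsto\omega_u$ is a homeomorphism from the set of solutions vanishing at $o$, with the topology of locally uniform convergence, onto the set of all probability measures on $\bM$, with the weak topology.
\end{thmA}

For $q=2$, $L_u$ is the Doob transform of $\Delta$ by $e^{-u}$, and $\omega_u$ is the Martin measure of this harmonic function. Theorem A is then the theorem of Anderson and Schoen \cite{AS}, extended to other linear operators by Ancona \cite{An}. For $q\ne2$ we know of no earlier classification, even in the hyperbolic plane.

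In bounded Euclidean domains, Nguyen-Phuoc and V\'eron \cite{NV} attached a boundary trace to the positive solutions of (\ref{E}), on the model of the theory of $\Delta u=u^q$ completed by Marcus \cite{Ma}. That trace records the boundary values of $u$. The measure $\omega_u$ is an object dual to the boundary values (see (\ref{deriv})), and it is defined for solutions of any sign, which need not have boundary values.\medskip

In $\R^N$, the solutions of
\begin{equation}\label{El}
-\Delta u+|\nabla u|^q=\lambda
\end{equation}
are constant if $\lambda=0$. For $\lambda>0$ we obtain

\begin{thmB}
Let $q>1$ and $\lambda>0$. Any solution $u\in C^2(\R^N)$ of (\ref{El}) is concave, and $\nabla u$ converges almost surely along the diffusion generated by $L_u$ and issued from $0$. The map which sends $u$ to the law of this limit is a bijection from the set of solutions vanishing at $0$ onto the set of probability measures on the sphere $\{|\xi|^q=\lambda\}$.
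\end{thmB}

For $q=2$ this is the representation of the positive solutions of $\Delta h=\lambda h$ due to Caffarelli and Littman \cite{CL}. Equation (\ref{El}) is an ergodic problem in the sense of Lasry and Lions \cite{LL}. For such problems the solution is typically unique when the optimal diffusion is recurrent, and the diffusion is transient for noncritical values of the constant (Kaise and Sheu \cite{KS}, Ichihara \cite{Ic}). Theorem B describes the whole set of solutions in a transient case. For first order equations, representation formulas of min-plus type were given by Ishii and Mitake \cite{IM}.\medskip

Theorem B will follow from a result on the evolution equation
\begin{equation}\label{P}
u_t-\Delta u+H(\nabla u)=0\qquad\text{in }\R^N\times\R .
\end{equation}
Here $N\geq 1$, and the diffusion runs backwards in time:
$$dX_s=-DH(\nabla u(X_s,-s))\,ds+\sqrt2\,dW_s,\qquad X_0=0 .$$

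\begin{thmC}
Let $H\in C^2(\R^N)$ with $D^2H>0$. For any solution $u$ of (\ref{P}) with bounded gradient, $\nabla u(X_s,-s)$ converges almost surely as $s\to\infty$. The map which sends $u$ to the law $\omega_u$ of this limit is a bijection from the set of such solutions vanishing at $(0,0)$ onto the set of compactly supported probability measures on $\R^N$.
\end{thmC}

If $H(\xi)=|\xi|^2$ the inverse map is $u=-\ln\int e^{-\xi\cdot x+|\xi|^2t}d\omega(\xi)$, which is Widder's formula \cite{Wi}. Liouville theorems for ancient solutions of slow growth are due to Souplet and Zhang \cite{SZ}. Taking $N=1$ and $w=u_x$, we find that {\it for every flux with $H''>0$, the bounded entire solutions of $w_t+H(w)_x=w_{xx}$ are in bijection with the compactly supported probability measures on $\R$}. This was known for Burgers' equation, see Gallay and Scheel \cite{GS}. For other fluxes we are aware only of particular entire solutions, such as viscous shocks and their mergers \cite{Se}.\medskip

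The main point in all three theorems is uniqueness. The verification identity of stochastic control, a probabilistic form of the adjoint method \cite{Ev}, expresses a nonnegative distance between two solutions through the mean values of their difference along the two diffusions. This distance could a priori be infinite. If the limit laws coincide, both diffusions follow the same random ray. We show that they follow it closely enough for the distance to be finite, and then that a finite distance must vanish. In negative curvature this rests on a random Morse lemma, close to the deviation inequalities of Mathieu and Sisto \cite{MS}. In $\R^N$ the paths deviate from the ray by $\sqrt s$, and we compensate for this by a gradient estimate of order $1/\sqrt s$ near the ray. For existence we maximize a dual functional, as in stochastic optimal transport (Mikami and Thieullen \cite{MT}).

The method uses the convexity of the equation with respect to $u$. It does not apply to the $p$-Laplacian for $p\neq2$, and that case remains open.

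\section{The linearized diffusion}

\subsection{Diffusions with bounded drift}
In this section $M$ is $\R^N$ or a manifold as in Theorem A. If $b$ is a bounded continuous vector field on $M$, possibly depending on time, the diffusion $X$ with generator $\Delta-\langle b,\nabla\,\cdot\,\rangle$ is obtained from Brownian motion by Girsanov's theorem. We denote its filtration by $(\cF_t)$. The following standard facts are consequences of Girsanov's formula and of the lower bounds for the heat kernel (see \cite{Hs}).\medskip

\noindent(D1) For $t>0$ the law of $X_t$ is equivalent to the volume measure. If $D>0$ and $0<\eta\leq1$, there is $c>0$, depending only on $M$, $D$, $\eta$ and $\sup|b|$, such that
$$\PP_x\big(d(X_t,y)<\eta\big)\geq c\qquad\text{whenever }d(x,y)\leq D,\ \tfrac12\leq t\leq1 .$$
In $\R^N$ only a bound of $b$ on $B_{D+2}(y)$ is needed.\smallskip

\noindent(D2) If the drifts $b_n$ are uniformly bounded and converge locally uniformly on $M\times[0,T)$, $T<\infty$, then the laws of the paths on $[0,T]$ converge in total variation.

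\subsection{The convexity identity}
For a strictly convex $C^1$ function $H$ we put
$$\cR(\eta,\xi)=H(\eta)-H(\xi)-\langle DH(\xi),\eta-\xi\rangle ,$$
which is positive unless $\eta=\xi$. Let $u_1,u_2$ solve $\Delta u=H(\nabla u)$, and set $L_i=\Delta-\langle DH(\nabla u_i),\nabla\,\cdot\,\rangle$ and $z=u_1-u_2$. Then
\begin{equation}\label{conv}
L_1z=-\cR(\nabla u_2,\nabla u_1),\qquad L_2z=\cR(\nabla u_1,\nabla u_2).
\end{equation}
Let $\E_i$ refer to the diffusion generated by $L_i$, both diffusions having the same starting point. If the gradients are bounded and the stopping time $\tau$ is integrable for both, It\^o's formula gives
\begin{equation}\label{id}
\E_2\,z(X_\tau)-\E_1\,z(X_\tau)=\E_1\!\int_0^\tau\!\cR(\nabla u_2,\nabla u_1)\,dt+\E_2\!\int_0^\tau\!\cR(\nabla u_1,\nabla u_2)\,dt .
\end{equation}
The same formulas hold for solutions of $v_s+\Delta v=H(\nabla v)$, with $\partial_s$ added to $L_i$.

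\section{Solutions on negatively curved manifolds}

Throughout this section $M$ is as in Theorem A and $H(\xi)=|\xi|^q$. We identify $\bM$ with the unit sphere of $T_oM$, and $\gamma_\xi$ is the unit speed ray from $o$ to $\xi$. We put $r=d(o,\cdot)$ and $\rho=\ln\cosh r$. By the comparison theorems,
\begin{equation}\label{rho}
|\nabla\rho|\leq1,\qquad 1\leq\Delta\rho\leq C,\qquad|\rho-r|\leq1 .
\end{equation}
By (\ref{grad}) all solutions satisfy $|\nabla u|\leq A$, with $A=A(N,q,B)$. Hence $\Delta u$ is bounded. Since the geometry is bounded, the gradients are uniformly H\"older continuous. The set $\mathcal U$ of solutions vanishing at $o$ is therefore compact in $C^1_{loc}(M)$.

\subsection{Behaviour of the paths}

\begin{lemma}\label{paths}
Let $u$ solve (\ref{E}) and let $X$ be generated by $L_u$, with $X_0=o$. The following hold uniformly with respect to $u$, for integers $n\geq1$.

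\noindent(i) $\PP(r(X_n)\leq cn)\leq e^{-cn}$ for some $c>0$.

\noindent(ii) $X_t$ converges almost surely to some $X_\infty\in\bM$, and the angle at $o$ between $X_n$ and $X_\infty$ tends to $0$ in probability.

\noindent(iii) There are random variables $D_n\geq1$, with $\sup_n\E D_n^k<\infty$ for every $k$, such that
$$d(X_n,\gamma_{X_\infty})+d(X_{n-1},X_n)\leq D_n .$$
\end{lemma}

\begin{proof}
{\it Step 1: A function which decreases along the paths.} Fix $\epsilon>0$ with $\epsilon^{q-1}\leq\frac12$ and put $\Psi=u-\epsilon\rho$, so that $|\nabla\Psi|\leq A+1$. Since $L_uu=-(q-1)|\nabla u|^q$, Young's inequality and (\ref{rho}) give
$$L_u\Psi\leq-(q-1)|\nabla u|^q+\epsilon q|\nabla u|^{q-1}-\epsilon\leq\epsilon^q-\epsilon\leq-\frac\epsilon2 .$$
Let $c_1=\epsilon/8$. For $\theta>0$ small we have $L_ue^{\theta\Psi}\leq-2c_1\theta e^{\theta\Psi}$. Hence, for $i\leq j$ and $\mu\geq0$,
\begin{equation}\label{tail1}
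\PP\big(\Psi(X_i)-\Psi(X_j)\leq c_1(j-i)-\mu\big)\leq e^{-\theta c_1(j-i)-\theta\mu}.
\end{equation}
This implies (i), because $\Psi$ is Lipschitz.

Let $\ell_l=\sup_{l\leq t\leq l+1}d(X_l,X_t)$. It\^o's formula for $\ln\cosh d(X_l,\cdot)$ shows that $\E[e^{k\ell_l}|\cF_l]\leq C_k$ for every $k$. Put $\kappa=C_2+1$. Burkholder's inequality, applied to the martingale differences $e^{2\ell_l}-\E[e^{2\ell_l}|\cF_l]$, gives for $i<j$ and every $m$
\begin{equation}\label{tail2}
\PP\Big(\sum_{i\leq l<j}e^{2\ell_l}\geq\kappa(j-i)+\mu\Big)\leq C'_m(j-i+\mu)^{-m}.
\end{equation}
Let $K_n$ be the least number $\geq1$ such that, for all integers $0\leq i\leq n\leq j$,
\begin{equation}\label{K}
(A+1)\,d(X_i,X_j)\geq c_1(j-i)-K_n,\qquad\sum_{i\leq l<j}e^{2\ell_l}\leq\kappa(j-i)+K_n .
\end{equation}
At most $k+1$ of these pairs satisfy $j-i=k$. By (\ref{tail1}) and (\ref{tail2}), every moment of $K_n$ is thus bounded independently of $n$ and $u$.\smallskip

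\noindent{\it Step 2: Convergence.} By (\ref{K}) with $n=0$, $r(X_l)$ grows linearly and $\ell_l$ at most logarithmically, with constants controlled by $K_0$. When $r(X_l)>\ell_l$, the angle at $o$ between $X_l$ and $X_t$, for $l\leq t\leq l+1$, is at most $\ell_l/\sinh(r(X_l)-\ell_l)$. Summing over $l$ gives (ii).\smallskip

\noindent{\it Step 3: Distance to the ray.} Let $m>n$, let $\gamma$ be the geodesic segment from $o$ to $X_m$, and let $h>0$ be a constant fixed below. Suppose $d(X_n,\gamma)>h$. Let $i<n<j$ be the integers closest to $n$ for which $X_i$ and $X_j$ are within distance $h$ of $\gamma$.

If $i\leq l<j$, the segment $[X_l,X_{l+1}]$ stays at distance at least $h-\ell_l$ from $\gamma$. At distance $\delta$ from $\gamma$, the nearest point projection onto $\gamma$ multiplies lengths by at most $1/\cosh\delta$. The projection of this segment therefore has length at most $2e^{2\ell_l-h}$. By (\ref{K}),
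$$\frac{c_1(j-i)-K_n}{A+1}\leq d(X_i,X_j)\leq2h+2e^{-h}\big(\kappa(j-i)+K_n\big).$$
Choose $h$ so that $4\kappa e^{-h}(A+1)\leq c_1$. Then $j-i\leq CK_n$, and
$$d(X_n,\gamma)\leq h+\sum_{i\leq l<j}\ell_l\leq CK_n .$$
We let $m\to\infty$. Since also $\ell_{n-1}\leq\kappa+K_n$, (iii) holds with $D_n=CK_n$.
\end{proof}

By (D2) and the uniformity in (ii), {\it the map $u\mapsto\omega_u$ is continuous on $\mathcal U$}.

For $R>0$ let $\tau_R$ be the first integer $n$ such that $r(X_n)\geq R$. It is integrable by (i). We put
$$\delta_R=d\big(X_{\tau_R},\gamma_{X_\infty}(R)\big).$$

\begin{lemma}\label{ces}
There holds $\int_0^T\E\,\delta_R^2\,dR\leq CT$ for all $T\geq1$.
\end{lemma}

\begin{proof}
If $\tau_R=n$, then $r(X_{n-1})<R\leq r(X_n)\leq R+D_n$, so that $\delta_R\leq3D_n$. Moreover the set of such $R$ has length at most $D_n$. By the Cauchy-Schwarz inequality and Lemma \ref{paths},
$$\int_0^T\E\,\delta_R^2\,dR\leq9\sum_{n\geq1}\E\big[D_n^3\,{\bf 1}_{\{r(X_{n-1})<T\}}\big]\leq C\sum_{n\geq0}\PP(r(X_n)<T)^{1/2}\leq CT.\qedhere$$
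\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{uniqM}
If two solutions of (\ref{E}) satisfy $\omega_{u_1}=\omega_{u_2}$, then $u_1-u_2$ is constant.
\end{proposition}

\begin{proof}
Put $z=u_1-u_2$ and let $\cE(R)$ be the right-hand side of (\ref{id}) for $\tau=\tau_R$. It is nonnegative and nondecreasing. By hypothesis $z(\gamma_{X_\infty}(R))$ has the same expectation for the two diffusions. Therefore
\begin{equation}\label{ER}
\cE(R)\leq\sum_{i=1,2}\E_i\big|z(X_{\tau_R})-z(\gamma_{X_\infty}(R))\big|\leq2A\sum_{i=1,2}\E_i\,\delta_R .
\end{equation}
Averaging over $R\in(0,T)$ and using Lemma \ref{ces}, we obtain $\cE(\infty)<\infty$.

Next fix $D>0$ and let $g(x)=\sup_{B_D(x)}|\nabla z|$. We claim that
\begin{equation}\label{g0}
\lim_{R\to\infty}\E_i\,g(X_{\tau_R})=0,\qquad i=1,2 .
\end{equation}
Take for instance $i=1$, and let $e(x)$ be the expectation of $\int_0^1\cR(\nabla u_2,\nabla u_1)\,dt$ for the diffusion issued from $x$. By the Markov property and the finiteness of $\cE(\infty)$,
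$$\E_1\,e(X_{\tau_R})\leq\E_1\int_{\tau_R}^\infty\cR(\nabla u_2,\nabla u_1)\,dt\longrightarrow0 .$$
Suppose $g(x)\geq\epsilon$. By uniform H\"older continuity, $|\nabla z|\geq\epsilon/2$ on a ball of radius $\eta(\epsilon)$ centred in $\overline B_D(x)$. On this ball $\cR(\nabla u_2,\nabla u_1)$ is bounded below by a positive constant depending on $\epsilon$, $q$ and $A$. By (D1), $e(x)\geq c(\epsilon,D)>0$. Since $g$ is bounded, (\ref{g0}) follows.

Distinguishing the cases $\delta_R<D$ and $\delta_R\geq D$, we have
$$\big|z(X_{\tau_R})-z(\gamma_{X_\infty}(R))\big|\leq D\,g(X_{\tau_R})+\frac{2A}{D}\,\delta_R^2 .$$
We insert this in the first inequality of (\ref{ER}), average over $(0,T)$ and let $T\to\infty$. This gives $\cE(\infty)\leq C/D$ with $C$ independent of $D$. Thus $\cE(\infty)=0$, and $\nabla z\equiv0$ by (D1).
\end{proof}

\subsection{Existence}

We use two results on the linear problem. First, every $f\in C(\bM)$ has a harmonic extension $h_f\in C(M\cup\bM)$ (Anderson \cite{A}, Sullivan \cite{Su}). Second, if $f$ is Lipschitz, it has an extension $\tilde f\in C(M\cup\bM)$, smooth in $M$, such that $|\nabla\tilde f|+|\Delta\tilde f|\leq C_fe^{-r}$ (Anderson and Schoen \cite[Section 3]{AS}). The barriers below are adapted from theirs.

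\begin{lemma}\label{dir}
If $f$ is Lipschitz on $\bM$, there is a unique solution $u_f\in C(M\cup\bM)$ of (\ref{E}) equal to $f$ on $\bM$. Furthermore $u_f\leq h_f$ and $|u_f-u_{f'}|\leq\|f-f'\|_\infty$.
\end{lemma}

\begin{proof}
Uniqueness and the two inequalities follow from the maximum principle. Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and let $\epsilon^{q-1}=\frac18$. For $R_1$ large put
$$F=\chi(\rho/R_1)\tilde f,\qquad\phi=\epsilon\ln\big(1+e^{R_1-\rho/2}\big).$$
Let $\psi=-d\phi/d\rho$. Then $\frac\epsilon4\min\{1,e^{R_1-\rho/2}\}\leq\psi\leq\frac\epsilon2$ and $d^2\phi/d\rho^2\leq\psi/2$. By (\ref{rho}), $\Delta\phi\leq-\psi/2$.

The quantity $|\nabla F|+|\Delta F|$ is at most $C/R_1$ where $\rho\leq2R_1$, and at most $Ce^{-\rho}$ elsewhere. It is therefore at most $\psi/4$ if $R_1$ is large. Consequently $\overline u=F+\phi$ is superharmonic, and $\underline u=F-\phi$ satisfies
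$$\Delta\underline u\geq\psi/4\geq(2\psi)^q\geq|\nabla\underline u|^q .$$
Both functions are equal to $f$ on $\bM$.

For $k\geq1$ let $H_k$ be Lipschitz on $[0,\infty)$ and smooth on $(0,\infty)$, with $H_k(\sigma)=\sigma^q$ for $\sigma\leq k$ and $H_k(\sigma)\geq k^{q-1}\sigma$ for $\sigma\geq k$. Let $u_R$ be the classical solution of $\Delta u=H_k(|\nabla u|)$ in $B_R(o)$ which equals $\underline u$ on $\partial B_R(o)$. If $C$ is large, independently of $R$ and $k$, the function $\underline u+C(\ln\cosh R-\rho)$ is superharmonic. By comparison,
$$\underline u\leq u_R\leq\min\big\{\overline u,\ \underline u+C(\ln\cosh R-\rho)\big\}.$$
Hence $|\nabla u_R|\leq C+1$ on $\partial B_R(o)$. At a positive interior maximum of $|\nabla u_R|$, Bochner's formula gives
$$H_k(|\nabla u_R|)^2\leq N|D^2u_R|^2\leq N(N-1)B^2|\nabla u_R|^2 .$$
Choosing $k>C+1$ with $k^{q-1}>NB$, we obtain $|\nabla u_R|\leq k$. Thus $u_R$ solves (\ref{E}) in $B_R(o)$, and a subsequence converges to the desired solution as $R\to\infty$.
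\end{proof}

\noindent{\it Proof of Theorem A.} We know that $u\mapsto\omega_u$ is continuous and injective on the compact set $\mathcal U$. It remains to prove that its image is dense.

Write $\omega_f=\omega_{u_f}$. By (\ref{conv}), $u_{f'}-u_f$ is a bounded submartingale along the diffusion of $u_f$, and a bounded supermartingale along that of $u_{f'}$. Therefore
\begin{equation}\label{deriv}
\int(f'-f)\,d\omega_{f'}\leq u_{f'}(o)-u_f(o)\leq\int(f'-f)\,d\omega_f .
\end{equation}
Since $\omega_f$ depends continuously on $f$, it is the Gateaux derivative of $f\mapsto u_f(o)$.

Let $\omega$ be a probability measure on $\bM$ and let $f_1,\dots,f_k$ be Lipschitz functions. For $a\in\R^k$ put $f_a=\sum a_jf_j$. Given $\eta>0$, the continuity of the $h_{f_j}$ provides $R_\eta$ such that $h_{f_a}(\gamma_\xi(R_\eta))\leq f_a(\xi)+\eta|a|$ for all $a$ and $\xi$. We take for $\xi$ a minimum point of $f_a$, and use $u_{f_a}\leq h_{f_a}$ and $|\nabla u_{f_a}|\leq A$. This gives
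$$u_{f_a}(o)\leq\min f_a+\eta|a|+AR_\eta\leq\int f_a\,d\omega+\eta|a|+AR_\eta .$$
For $\epsilon>0$ the function
$$a\mapsto u_{f_a}(o)-\int f_a\,d\omega-\epsilon|a|^2$$
thus attains its maximum at some $a^\epsilon$. It vanishes at $0$, so $\epsilon|a^\epsilon|^2\leq\eta|a^\epsilon|+AR_\eta$. Since $\eta$ is arbitrary, $\epsilon|a^\epsilon|\to0$ as $\epsilon\to0$. At the maximum the derivatives vanish, that is,
$$\int f_j\,d\omega_{f_{a^\epsilon}}-\int f_j\,d\omega=2\epsilon a_j^\epsilon\longrightarrow0,\qquad j=1,\dots,k .$$
Lipschitz functions are dense in $C(\bM)$, so $\omega$ belongs to the closure of the image.\qed\medskip

\noindent{\it Remark.} In the hyperbolic space $\mathbb H^N$, let $b_\xi$ be the Busemann function of $\xi$. Then $u=(N-1)^{1/(q-1)}b_\xi$ is a solution, and $L_ub_\xi=-(q-1)(N-1)$. Hence $b_\xi(X_t)\to-\infty$ and $\omega_u=\delta_\xi$. Theorem A says that these solutions can be superposed, in exactly one way, according to any probability measure.

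\section{Entire solutions in $\R^N$}

We reverse time in (\ref{P}) and consider
\begin{equation}\label{V}
v_s+\Delta v=H(\nabla v).
\end{equation}
To treat Theorems B and C together, we assume that $H\in C^{1,\alpha}_{loc}(\R^N)$ is strictly convex. We denote by $O$ an open set in which $H$ is $C^2$ and $D^2H>0$. If $K\subset O$ is compact, then for $\xi\in K$ and $|\eta|\leq A$,
\begin{equation}\label{quad}
\begin{array}{c}
c|\eta-\xi|^2\leq\cR(\eta,\xi),\ \cR(\xi,\eta)\leq C|\eta-\xi|^2,\\[1mm]
|DH(\eta)-DH(\xi)|\leq C|\eta-\xi| .
\end{array}
\end{equation}
In this section constants depend only on $N$, $H$, $K$ and $A$, unless otherwise indicated.

Let $v$ be a classical solution for $s<T$, where $0<T\leq\infty$, with $|\nabla v|\leq A$. By parabolic regularity, $v_s$ and $D^2v$ are bounded and H\"older continuous, uniformly at positive distance from $\{s=T\}$. Moreover $\nabla v$ and $v_s$ are classical solutions of $\mathcal Lw=0$, where
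$$\mathcal L=\partial_s+\Delta-DH(\nabla v)\cdot\nabla .$$
Let $X$ be the diffusion with drift $-DH(\nabla v)$ and $X_0=0$, and put
$$P_s=\nabla v(X_s,s),\qquad Q_s=v_s(X_s,s),\qquad\Lambda_s=-\Delta v(X_s,s)=Q_s-H(P_s).$$
Then $P$ and $Q$ are martingales on $[0,T)$, and $P$ is bounded. Hence $P_s$ has a limit $P_T$ as $s\to T$, and
\begin{equation}\label{var}
\E|P_T-P_s|^2=2\,\E\int_s^T|D^2v|^2(X_\sigma,\sigma)\,d\sigma .
\end{equation}
We denote by $\omega_v$ the law of $P_T$.

If $T=\infty$, then $Q$ is bounded as well, so $\Lambda_s$ converges. By (\ref{var}) its limit is $0$. In that case
\begin{equation}\label{Q}
Q_s=\E[H(P_\infty)|\cF_s],\qquad\Lambda_s=\E[\cR(P_\infty,P_s)|\cF_s].
\end{equation}

\begin{theorem}\label{main}
Let $\omega$ be a probability measure with compact support in $O$. There exists a solution $v$ of (\ref{V}) in $\R^N\times\R$, with bounded gradient, such that $\omega_v=\omega$. It is unique up to an additive constant.
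\end{theorem}

\subsection{A priori estimates}

\begin{lemma}\label{concave}
Any solution of (\ref{V}) in $\R^N\times\R$ with bounded gradient is concave in $(x,s)$.
\end{lemma}

\begin{proof}
Let $h\in\R^N\times[0,\infty)$ and $w=v(\cdot+h)+v(\cdot-h)-2v$. The function $w$ is bounded, and $\mathcal Lw\geq0$ because $H$ is convex. Suppose $m=\sup w>0$. After replacing $v$ by a limit of normalized translates, we may assume $w(0,0)=m$. By the strong maximum principle, $w\equiv m$ for $s\geq0$. Then $v(nh)$ grows quadratically in $n$, which is impossible since $v$ is Lipschitz.
\end{proof}

The next estimate is of Oleinik type.

\begin{lemma}\label{rate}
Let $0<T\leq\infty$ and let $v$ solve (\ref{V}) for $s<T$. Assume that $v$ is concave in $x$, $|\nabla v|\leq A$, and $\omega_v$ is supported in the compact set $K\subset O$. Then, for $0<s<T$,
\begin{equation}\label{rate1}
\E|P_T-P_s|^2\leq\frac Cs,\qquad\E\big|X_s+sDH(P_T)\big|^2\leq Cs .
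\end{equation}
\end{lemma}

\begin{proof}
By concavity $Q_\sigma\geq H(P_\sigma)$. Letting $\sigma\to T$ in $Q_s=\E[Q_\sigma|\cF_s]$, we get $Q_s\geq\E[H(P_T)|\cF_s]$. Since $P$ is a martingale,
\begin{equation}\label{Lam}
\Lambda_s\geq\E[\cR(P_T,P_s)|\cF_s]\geq c\,\E\big[|P_T-P_s|^2\big|\cF_s\big].
\end{equation}
Put $V(s)=\E|P_T-P_s|^2$. By (\ref{var}) and (\ref{Lam}), $-V'\geq\frac2N(\E\Lambda_s)^2\geq cV^2$, and the first estimate follows. The second follows from the first, (\ref{quad}), Minkowski's inequality and the identity
$$X_s+sDH(P_T)=\sqrt2\,W_s-\int_0^s\big(DH(P_\sigma)-DH(P_T)\big)d\sigma .\qedhere$$
\end{proof}

So the paths stay at distance $O(\sqrt s)$ from a ray $x=-sDH(\xi)$, where $\xi$ has law $\omega_v$. We now estimate the gradient in a whole neighbourhood of this ray. For $\xi\in K$, $S>0$ and a constant $C_0$, put
$$\Xi_v(\xi,S)=\sup\Big\{\Big(\sqrt S\,\big|\nabla v\big(y-sDH(\xi),s\big)-\xi\big|-C_0\frac{|y|}{\sqrt S}\Big)_+:\ y\in\R^N,\ \frac S2\leq s\leq S\Big\}.$$

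\begin{lemma}\label{tube}
Let $v$ be as in Lemma \ref{rate}, with $T=\infty$. There are constants $C_0$ and $C$ such that $\int\Xi_v(\xi,S)^2d\omega_v(\xi)\leq C$ for all $S>0$.
\end{lemma}

\begin{proof}
Fix $\xi\in K$ and define
$$g(y,s)=\xi\cdot x+H(\xi)s-v(x,s),\qquad\text{where }x=y-sDH(\xi).$$
By Lemma \ref{concave}, $g$ is convex in $(y,s)$. Furthermore $\nabla g=\xi-\nabla v$, and (\ref{V}) gives
\begin{equation}\label{gs}
-g_s=\cR(\nabla v,\xi)-\Delta v\geq c|\nabla g|^2 .
\end{equation}
Let $s_0=S/8$ and $y_0\in\R^N$, and put $\Theta^2=|y_0|^2/S+S|g_s(y_0,s_0)|$. By (\ref{gs}), $|\nabla g(y_0,s_0)|\leq C\Theta/\sqrt S$.

Take $y\in\R^N$ and $S/2\leq s\leq S$. Along a straight line with velocity $w$, the derivative of $g$ with respect to time is $g_s+w\cdot\nabla g$, which is at most $C|w|^2$ by (\ref{gs}). Applying this to the segment from $(y_0,s_0)$ to $(y,s/2)$, we get
$$g(y,s/2)\leq g(y_0,s_0)+C\big(\Theta^2+|y|^2/S\big).$$
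Since $g$ lies above its tangent plane at $(y_0,s_0)$,
$$g(y,s)\geq g(y_0,s_0)-C\big(\Theta^2+|y|^2/S\big).$$
By (\ref{gs}) and convexity in $s$,
$$c|\nabla g(y,s)|^2\leq-g_s(y,s)\leq\frac2s\big(g(y,s/2)-g(y,s)\big)\leq\frac CS\Big(\Theta^2+\frac{|y|^2}S\Big).$$
Thus $\Xi_v(\xi,S)\leq C\Theta$ for a suitable $C_0$, whatever the choice of $y_0$.

We apply this with $\xi=P_\infty$ and $y_0=X_{s_0}+s_0DH(P_\infty)$. Then $|g_s(y_0,s_0)|=\cR(P_{s_0},P_\infty)+\Lambda_{s_0}$. By (\ref{quad}), (\ref{Q}) and (\ref{rate1}), $\E\,\Theta^2\leq C$.
\end{proof}

\subsection{Uniqueness}

Let $v_1,v_2$ be solutions in $\R^N\times\R$ with gradients bounded by $A$ and $\omega_{v_1}=\omega_{v_2}=\omega$, where $K={\rm supp}\,\omega\subset O$. Put
$$z=v_1-v_2,\qquad\zeta_S(\xi)=z(-SDH(\xi),S),\qquad\Xi=\Xi_{v_1}+\Xi_{v_2}.$$
By the definition of $\Xi$,
\begin{equation}\label{osc}
\big|z(y-SDH(\xi),S)-\zeta_S(\xi)\big|\leq\frac{|y|}{\sqrt S}\Big(\Xi(\xi,S)+2C_0\frac{|y|}{\sqrt S}\Big).
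\end{equation}
Let $\cE(S)$ be the right-hand side of (\ref{id}) for $\tau=S$.\medskip

\noindent{\it Step 1: $\cE(\infty)$ is finite.} We apply (\ref{osc}) with $\xi=P_\infty$ and $y=X_S+SDH(P_\infty)$. By Lemmas \ref{rate} and \ref{tube},
$$\E_i\big|z(X_S,S)-\zeta_S(P_\infty)\big|\leq C,\qquad i=1,2 .$$
The expectation of $\zeta_S(P_\infty)$ is $\int\zeta_S\,d\omega$ for both diffusions. Hence (\ref{id}) gives $\cE(S)\leq C$ for all $S$.\medskip

\noindent{\it Step 2: $z(X_s,s)$ converges in $L^1(\PP_i)$.} Take for instance $i=1$, and let $K'\subset O$ be a compact neighbourhood of $K$. If $P_s\in K'$, then $|\nabla z|^2\leq C\cR(\nabla v_2,\nabla v_1)$ at $(X_s,s)$, by (\ref{quad}) for $K'$. If $P_s\notin K'$, then $\Lambda_s\geq c>0$ by (\ref{Lam}). In both cases
$$|\nabla z(X_s,s)|^2\leq C\big(\cR(\nabla v_2,\nabla v_1)+\Lambda_s^2\big).$$
The right-hand side is integrable with respect to $d\PP_1\,ds$, by Step 1 and (\ref{var}). So the martingale part of $z(X_s,s)$ is bounded in $L^2$, and its drift is integrable by (\ref{conv}). Let $Z_i$ denote the limit. By (\ref{id}),
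\begin{equation}\label{lim}
\cE(\infty)=\E_2Z_2-\E_1Z_1 .
\end{equation}

\noindent{\it Step 3: $\zeta_S(P_\infty)\to Z_i$ in $\PP_i$-probability.} Fix $\epsilon>0$ and $m>0$. Let $G_S$ be the set of $x\in\R^N$ for which there exists $\xi\in K$ with
$$\Xi(\xi,S)\leq m,\qquad\big|x+\tfrac S2DH(\xi)\big|\leq m\sqrt S,\qquad\big|\zeta_S(\xi)-z(x,\tfrac S2)\big|\geq\epsilon .$$
This is a closed, nonrandom set. Take $x\in G_S$ with a corresponding $\xi$, and start the diffusion at $(x,S/2)$. Consider the rescaled process
$$\hat Y_t=S^{-1/2}\big(X_s+sDH(\xi)\big),\qquad s=\tfrac S2+St,\quad0\leq t\leq\tfrac12 .$$
It starts in $\overline B_m(0)$ and its diffusion coefficient is $\sqrt2$. By (\ref{quad}) and the definition of $\Xi$, its drift is bounded by $C(m+|\hat Y_t|)$.

Choose $0<\eta\leq1$ with $\eta(m+2C_0\eta)\leq\epsilon/2$. By (D1), $|\hat Y_{1/2}|<\eta$ with probability at least $c_0=c_0(m,\epsilon)>0$, independently of $S$ and $x$. On this event (\ref{osc}) gives $|z(X_S,S)-z(x,S/2)|\geq\epsilon/2$. By the Markov property and Step 2,
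$$c_0\,\PP_i(X_{S/2}\in G_S)\leq\PP_i\big(|z(X_S,S)-z(X_{S/2},S/2)|\geq\epsilon/2\big)\longrightarrow0 .$$
By Lemmas \ref{rate} and \ref{tube}, the first two conditions defining $G_S$ hold for $x=X_{S/2}$ and $\xi=P_\infty$ outside an event of probability at most $C/m^2$. Therefore
$$\limsup_{S\to\infty}\PP_i\big(|\zeta_S(P_\infty)-z(X_{S/2},S/2)|\geq\epsilon\big)\leq C/m^2 .$$
Since $m$ and $\epsilon$ are arbitrary, the claim follows.\medskip

\noindent{\it Step 4: Conclusion.} By Step 3 the functions $\zeta_S$ converge in $\omega$-measure to a function $\zeta$, and $Z_i=\zeta(P_\infty)$ holds $\PP_i$-almost surely for $i=1,2$. Thus $\E_1Z_1=\int\zeta\,d\omega=\E_2Z_2$, and $\cE(\infty)=0$ by (\ref{lim}).

By (D1), $\nabla z=0$ for $s\geq0$. Equation (\ref{V}) then shows that $z$ is constant for $s\geq0$. By the maximum principle it is constant everywhere.\qed

\subsection{Existence}

Let $K={\rm supp}\,\omega$ and $A=\max_K|\xi|$. We first solve the problem on a finite time interval for a discrete measure.

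\begin{lemma}\label{disc}
Let $0<T<\infty$, and let $\mu=\sum_{j=1}^k\mu_j\delta_{\xi_j}$ be a probability measure, with $\mu_j>0$ and distinct $\xi_j\in K$. There is a solution $v$ of (\ref{V}) for $s<T$, concave in $x$, with $|\nabla v|\leq A$ and $\omega_v=\mu$.
\end{lemma}

\begin{proof}
For $a\in\R^k$ let $v^a$ be the Lipschitz in $x$ solution of (\ref{V}) with terminal value
$$g^a(x)=\min_j\big(\xi_j\cdot x+H(\xi_j)T+a_j\big).$$
The comparison principle gives $|\nabla v^a|\leq A$ and $|v^a-v^{a'}|\leq|a-a'|$. Comparison with the affine solutions gives $v^a(0,0)\leq\min_ja_j$. Comparison with the subsolutions $\frac12(v^a(\cdot+h,s)+v^a(\cdot-h,s))$ shows that $v^a$ is concave in $x$.

By (D1), $g^a$ is almost surely differentiable at $X_T$. By concavity, $P_T=\nabla g^a(X_T)$. Hence $P_T$ takes its values in $\{\xi_1,\dots,\xi_k\}$. By (D1) and (D2), the probabilities $p_j(a)=\PP_a(P_T=\xi_j)$ are continuous in $a$.

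The function $J(a)=v^a(0,0)-\sum\mu_ja_j$ is continuous, and it is unchanged when the same constant is added to all the $a_j$. It tends to $-\infty$ as $\max a_j-\min a_j\to\infty$. It therefore has a maximum point $a$.

Let $a'=a+te_j$ with $t\in\R$. Where $\nabla g^{a'}=\xi_l$ we have $g^{a'}-g^a\geq a'_l-a_l$. By (\ref{conv}), $v^{a'}-v^a$ is a supermartingale along the diffusion of $v^{a'}$. Hence
$$0\geq J(a')-J(a)\geq\E_{a'}\big[(g^{a'}-g^a)(X_T)\big]-t\mu_j\geq t\big(p_j(a')-\mu_j\big).$$
Letting $t\to0$ from both sides, we obtain $p_j(a)=\mu_j$.
\end{proof}

\noindent{\it End of the proof of Theorem \ref{main}.} Let $\mu^n$ be finitely supported probability measures on $K$ which converge to $\omega$. Let $v^n$ be given by Lemma \ref{disc} with $\mu=\mu^n$ and $T=n$. A subsequence of $v^n-v^n(0,0)$ converges, locally uniformly together with its gradient, to a solution $v$ in $\R^N\times\R$ with $|\nabla v|\leq A$.

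Let $\varphi$ be a $1$-Lipschitz function and $0<s<n$. By Lemma \ref{rate},
$$\Big|\E\,\varphi(P^n_s)-\int\varphi\,d\mu^n\Big|\leq\frac C{\sqrt s},$$
with $C$ independent of $n$. We let $n\to\infty$, using (D2), and then $s\to\infty$. This gives $\omega_v=\omega$.\qed

\subsection{Applications}

\noindent{\it Proof of Theorem C.} Apply Theorem \ref{main} with $O=\R^N$ to $v(x,s)=u(x,-s)$. The measure $\omega_v$ has compact support because $\nabla u$ is bounded.\qed\medskip

The statement on conservation laws follows. Indeed a bounded entire solution $w$ determines, up to a constant, a solution $u$ of (\ref{P}) through $u_x=w$ and $u_t=w_x-H(w)$.\medskip

\noindent{\it Proof of Theorem B.} We take $H(\xi)=|\xi|^q$ and $O=\R^N\setminus\{0\}$. Any solution $u$ of (\ref{El}) in $\R^N$ has bounded gradient, by the interior Bernstein estimate of \cite{Li}, \cite[Appendix]{LL}. The function $v(x,s)=u(x)+\lambda s$ solves (\ref{V}), so $u$ is concave by Lemma \ref{concave}. Since $Q_s\equiv\lambda$, (\ref{Q}) gives $|P_\infty|^q=\lambda$ almost surely. Thus $\omega_v$ is supported in the sphere $\{|\xi|^q=\lambda\}\subset O$. By Theorem \ref{main} it determines $u$ up to a constant.

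Conversely, let $\omega$ be a probability measure on this sphere, and let $v$ be given by Theorem \ref{main}. By (\ref{Q}), $Q_s\equiv\lambda$. Hence $v_s=\lambda$ for $s>0$ by (D1), and then for all $s$ by the maximum principle. Therefore $v(x,s)=u(x)+\lambda s$, where $u$ solves (\ref{El}).\qed\medskip

\noindent{\it Remark.} For $H(\xi)=|\xi|^q$ with $q\neq2$, Theorem \ref{main} also classifies the time dependent solutions with bounded gradient whose measure is supported away from $\xi=0$. Uniqueness is not proved here when the support contains this degenerate point.

\end{document}
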